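# Compact hyperbolic Coxeter polytopes have dimension at most 15

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Compact Coxeter polytopes in $\mathbb H^d$ are known only for $d\le 8$ [Bug]. Vinberg [V1] proved that $d\le 29$. Burcroff [Bur], and independently Ma and Zheng, classified those with $d+4$ facets for $d=4,5$. Mcleod [M] settled the remaining case $d=6$.

Let $D(k)$ be the largest dimension of a compact Coxeter $d$-polytope with $d+k$ facets. Burcroff also proved that $D(k)\le 9,12,15,18,22,26$ for $k=5,\dots,10$ respectively. The best general bound known to us is in a recent preprint of Kolpakov [K]. It gives $d\le17$, and $d\le 15$ for arithmetic reflection groups, using linear programming certificates built on local estimates from companion manuscripts.

**Theorem.** *Every compact Coxeter polytope in $\mathbb H^d$ has $d\le15$. Equivalently, there is no cocompact discrete reflection group in $\mathbb H^d$ for $d\ge16$.*

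No arithmeticity is assumed. In particular $D(k)\le15$ for all $k$, which improves the known bound for every $k\ge8$.

Our starting point is Kolpakov's. He takes a vertex farthest from an interior point, obtains a tangent vector $x$ with $|x|<1$, and estimates the projections of $x$ to the components of the vertex diagram.

The main new idea is to take a *weighted* farthest vertex, with a weight that penalises large components. It then suffices to examine the edges at this vertex. Each node of the vertex diagram contributes $1/15$ to $|x|^2$ on average, except near certain short edges. These edges almost exclude one another, and we obtain $|x|^2\ge(d-1)/15$.

No earlier dimension bound is used. All decimals below are evaluations of explicit formulas and can be checked with a calculator.

## 2. Preliminaries

Let $P\subset\mathbb H^d\subset\mathbb R^{d,1}$ be a compact Coxeter polytope, $d\ge2$. The nodes of its diagram are its facets, with outward unit normals $e_a$. For $a\ne b$, the number $c(a,b)=-\langle e_a,e_b\rangle$ either equals $\cos(\pi/m)$ (label $m$) or exceeds $1$ (a dashed edge). Label 2 means no edge, and edges with label 3 are *simple*. Put $\gamma=\cos^2(\pi/5)=0.654508\ldots$

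We use the following standard facts [V2]. The polytope is simple, and a set of facets has a common point exactly when its diagram is elliptic. There are no parabolic subdiagrams, so every non-elliptic subdiagram contains a Lannér diagram. From Lannér's list [L] we need one consequence:

**(L)** A Lannér diagram with no dashed edge and no label $\ge5$ is a cycle. It is a triangle with some label 4, a square $(3,3,3,4)$ or $(3,4,3,4)$, or the pentagon $(3,3,3,3,4)$.

### Elliptic diagrams

Call $A_n,B_n,D_n,E_n,F_4$ *plain*, and call $H_3,H_4,I_2(m)$ $(m\ge5)$ *heavy*. Number nodes along the diagram. In $B_n$ the label 4 joins $n-1$ and $n$. In $D_n$ the branch node is $n-2$. In $H_n$ the label 5 joins 1 and 2.

A *tip* is an end of $A_n$ $(n\ge1)$, or node 1 of $B_n$ or $D_n$. Both nodes of $B_2$ and all leaves of $D_4$ count as tips.

For an elliptic diagram $D$, let $(w^D_{ab})$ be the inverse Gram matrix, and write $w_a=w_{aa}$. By the Neumann series, these entries are nonnegative and do not decrease when $D$ is enlarged. The standard values are:

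- In $A_n$, $w_{ij}=2i(n+1-j)/(n+1)$ for $i\le j$.
- In $B_n$, $w_{ij}=2i$ and $w_{in}=\sqrt2\,i$ for $i\le j<n$, and $w_n=n$.
- In $D_n$, $w_i=2i$ for $i\le n-2$, and $w_{n-1}=w_n=n/2$.
- In $E_n$ and $F_4$, all $w_a\ge8/3$, and neighbours of leaves have $w_a>6$. The branch nodes of $E_6,E_7,E_8$ have $w_a=12,24,60$. The middle nodes of $F_4$ have $w_a=12$.
- In heavy diagrams all $w_{ab}>2.34$. Moreover $w_a=2.894\ldots$ in $I_2(5)$, and $w_a>3.618$ in the others.

For a node $u\notin D$, define its *load* on $D$ and its *strength* at $a\in D$ to be
$$\sum_{b,b'\in D}c(u,b)c(u,b')w_{bb'}\qquad\text{and}\qquad \sigma_D(u,a)=\sum_{b\in D}c(u,b)\frac{w_{ab}}{\sqrt{w_a}}.$$
The diagram $D+u$ is elliptic exactly when the load is less than 1, and then $w_u^{D+u}=1/(1-\text{load})$. The load never equals 1, because there are no parabolic subdiagrams.

In a heavy diagram, a simple edge ending at $b$ contributes the following strength at $a$. In $I_2(m)$ it contributes $1/(2\sin\frac\pi m)$ if $a=b$, and $\frac12\cot\frac\pi m$ otherwise. In $H_3$ it contributes:

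| | $b=1$ | $b=2$ | $b=3$ |
|---|---|---|---|
| $a=1$ | 1.401 | 1.511 | 0.7557 |
| $a=2$ | 1.309 | 1.618 | $\sqrt\gamma$ |
| $a=3$ | 1.113 | 1.376 | 0.951 |

In $H_4$ every contribution exceeds $1.497$, and exceeds $1.618$ if $a=4$. For $(a,b)=(3,4),(1,3),(3,3)$ the contributions are $1.538,\ 2.995,\ 3.077$.

### Flips

Let $v$ be a vertex with diagram $S$, so that $|S|=d$. Define $\omega_a\in v^\perp$ by $\langle\omega_a,e_b\rangle=-\delta_{ab}$ for $a,b\in S$. Then $\langle\omega_a,\omega_b\rangle=w_{ab}$. For $u\notin S$ we have
$$e_u=\sqrt{\eta(u)}\,v+\bar u,\qquad \bar u=\sum_{b\in S}c(u,b)\omega_b,\qquad \eta(u)=|\bar u|^2-1>0 .$$
Here $|\bar u|^2$ is the load of $u$ on $S$. For distinct $u,u'\notin S$ it follows that
$$\sqrt{\eta(u)\eta(u')}=\langle\bar u,\bar u'\rangle+c(u,u').\tag{1}$$

The edge of $P$ leaving $v$ in the direction $\omega_a$ ends at a vertex $v'$ with diagram $S'=S-a+u$. We call $u$ the *flip* of $a$. A node $b\in S$ has flip $u$ exactly when $S-b+u$ is elliptic, that is, when $b$ lies in every Lannér subdiagram of $S+u$.

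For a node $a$ with flip $u$ we use the following notation:

- $C'$ is the component of $u$ in $S'$;
- $w=w_a^S$ and $w'=w_u^{S'}$;
- $\sigma=\sigma_S(u,a)$ and $\sigma'=\sigma_{S'}(a,u)$;
- $t=\cosh^2\ell$, where $\ell$ is the length of the edge $vv'$;
- $\kappa=c(a,u)+\sum_{b,b'\in S-a}c(a,b)c(u,b')w^{S-a}_{bb'}$.

Then
$$t=\sigma^2w'=\sigma'^2w=\kappa^2ww'=1+\eta(u)w'.\tag{2}$$
Indeed, $\langle e_u,v'\rangle=0$ gives $\tanh^2\ell=\eta(u)/\sigma^2$. The load of $u$ on $S-a$ is $|\bar u|^2-\sigma^2=1-1/w'$. The component of $e_a$ orthogonal to the span of $S-a$ is $-\omega_a/w$, which gives $\sigma=\kappa\sqrt w$. Symmetry between $v$ and $v'$ gives the remaining equality.

## 3. The weighted farthest vertex

Put $f_0=1$, $f_1=4/3$, $f_2=8/5$, and
$$f_n=\frac{5n+9}{13}\quad(3\le n\le12),\qquad f_n=\frac{23(n+15)}{117}\quad(n\ge12).$$
Define a weight $\phi$ on elliptic diagrams, multiplicative over components, by:

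- $\phi(A_n)=(4/3)^n/f_n$;
- $\phi(B_2)=1.24$ and $\phi(B_n)=1.24\,(4/3)^{n-3}$ for $n\ge3$;
- $\phi(D_4)=1.28$ and $\phi(D_n)=1.28\,(4/3)^{n-5}$ for $n\ge5$;
- $\phi(E_n)=\phi(F_4)=1.24$;
- $\phi(I_2(5))=17/18$ and $\phi(I_2(m))=1.005$ for $m\ge6$;
- $\phi(H_3)=1$ and $\phi(H_4)=13/12$.

For a node $a$ of a connected elliptic diagram $C$, put $N=\phi(C)/\phi(C-a)$ and $w=w_a^C$.

**Lemma 1.**

(a) *Always $N\le(w+2)/3$.*

(b) *Let $C$ be plain and $w>2$. If $a$ is adjacent to an end of $A_n$, or is node 2 of $B_n$ $(n\ge5)$ or $D_n$ $(n\ge7)$, then $N\le\frac13+0.4w$. Otherwise $N\le\frac13+0.327w$, except possibly when $C=A_n$ and $C-a=A_p+A_q$ with $p,q\ge3$ and $p+q\ge15$.*

(c) *If $a$ is a tip and $C\ne A_1,A_2,A_3$, then $N\le9w/13$.*

*Proof.* In $I_2(m)$ we have $N=\phi(C)$. In $H_3$ the values of $N$ are $\frac9{10},1,\frac{18}{17}$, and in $H_4$ they are $\frac{27}{32},\frac{39}{40},\frac{39}{34},\frac{13}{12}$. In $E_n$ and $F_4$ we have $N\le1.116$. In $B_2$ we have $N=1.24$. In $D_4$ we have $N=1.28$ at the centre and $N=0.9969\ldots$ at the leaves. These values satisfy the assertions.

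In $B_n$ $(n\ge3)$, node $i$ has $N=\theta f_{i-1}$. Here $\theta=4/3$ for $i\le n-3$, and $\theta=1,\ 0.93,\ 0.6975$ for $i=n-2,n-1,n$.

In $D_n$ $(n\ge5)$ the same formula holds with $\theta=4/3$ for $i\le n-5$, and $\theta=1,\ 0.7476\ldots,\ 0.72$ for $i=n-4,n-3,n-2$. The last two nodes have $N=0.405f_{n-1}$. The assertions for $B_n$ and $D_n$ follow, using $f_j\le0.4(j+2)$ for $j\ge2$.

Now let $C=A_n$ and $C-a=A_p+A_q$ with $p\le q$, so that $N=\frac43f_pf_q/f_n$.

*Case $p=0$.* Part (a) is the inequality $f_n/f_{n-1}\ge(2n+2)/(2n+1)$, which is immediate. The ratio $N/w$ equals $\frac23\bigl(1+\frac4{n(5n+9)}\bigr)$ for $4\le n\le12$, and $\frac23\bigl(1+\frac{14}{n(n+15)}\bigr)$ for $n\ge13$. This gives (c).

*Case $p=1$.* Applying the previous case twice gives $N\le\frac{16n^2-4}{9n(n+1)}<\frac29(w+4)$. This proves (a), and (b) for $n\ge9$. For $n=4,\dots,8$, part (b) follows from $N<1.28,\ 1.26,\ 1.33,\ 1.38,\ 1.42$.

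*Case $p=2$.* Here $N=\frac{32}{15}f_{n-3}/f_n$ and $w=6(n-2)/(n+1)$. Substitution verifies (b) for $5\le n\le14$. For $n\ge15$ the difference of the two sides is $0.162-\frac{5.886}{n+1}+\frac{6.4}{n+15}>0$. Part (a) follows from (b).

*Case $p\ge3$.* The sequence $g_j=f_j/(j+1.8)$ equals $5/13$ for $3\le j\le12$ and then decreases. Since $(p+1.8)(q+1.8)=(n+1)w/2+0.8(n+1.8)$, we have
$$N\le\tfrac{10}{39}(g_q/g_n)(w+1.6).$$
For $n\le15$ we have $g_q/g_n<1.096$, which gives (b) because $w\ge4$. In general $n\le2q+1$. So $g_q/g_n<1.3$ if $q\ge13$, while $g_q/g_n<1.311$ and $w\le13$ if $q\le12$. This gives (a). ∎

Fix $z\in P$. **From now on, $v$ is a vertex maximising $\cosh^2\operatorname{dist}(z,v)/\phi(S)$, where $S$ is the diagram of $v$.**

Write $z=H(v+x)$ with $H=\cosh\operatorname{dist}(z,v)$ and $x\in v^\perp$. For a component $C$ of $S$, let $\mathcal E(C)$ be the squared norm of the projection of $x$ to the span of $C$. Then
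$$\sum_C\mathcal E(C)=|x|^2=1-H^{-2}<1.\tag{3}$$
For $a\in C$ put $\alpha=\alpha_a=\langle x,\omega_a\rangle/\sqrt{w}$, so that $\mathcal E(C)\ge\alpha^2$. Let $N$ and $N'$ be the weight ratios of $a$ in $C$ and of its flip $u$ in $C'$. Define
$$F(t,R)=\frac{\sqrt t-\sqrt R}{\sqrt{t-1}} .$$
This function decreases in $R$, and it increases in $t$ where $Rt\ge1$.

**Lemma 2.**

(a) $\alpha\ge F(t,N'/N)$.

(b) *If $N'/N\le\mu t+R$ with $\mu\ge0$, $R>0$ and $\mu+R<1$, then $\alpha\ge\sqrt{R/(\mu+R)-R}$.*

(c) *If $A>0$ and $t\ge A(3N'-2)$, then $\alpha\ge\sqrt{1-\frac1{2A+1}-\frac2{3N}}$ whenever the radicand is positive.*

(d) *If $t\ge A\max(1,3N'-2)$, $A>1$ and $N\le(4A+4)/9$, then $\alpha\ge F(A,1/N)$. If also $t\ge2A$, then $\alpha\ge F(2A,4/(3N))$.*

*Proof.* We have $\cosh\operatorname{dist}(z,v')=H(\cosh\ell-\alpha\sinh\ell)$ and $\phi(S')/\phi(S)=N'/N$. Maximality of $v$ gives (a).

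For (b), put $\theta=\mu+R$ and $\beta=\sqrt{R/\theta-R}$. By Cauchy–Schwarz,
$$\bigl(\sqrt{\mu t+R}+\beta\sqrt{t-1}\bigr)^2\le\frac{\mu t+R}{\theta}+\frac{\beta^2(t-1)}{1-\theta}=t .$$
Part (c) is (b) with $\mu=1/(3NA)$ and $R=2/(3N)$.

For (d), take the same $\mu,R$ and put $s=1/(t-1)$. Then $F(t,\mu t+R)=\sqrt{1+s}-\sqrt{\mu+\theta s}$. This increases in $t$ where $\mu+R/t\le\theta^2$. The bound on $N$ ensures that condition for all $t\ge A$. ∎

Define the *quality* of $a$ by
$$Q(a)=\sigma'^2/\max(1,3N'-2).$$
The hypotheses on $t$ in (c) and in the first part of (d) hold for every $A\le Q(a)w$. By (2) and Lemma 1(a), $Q(a)\ge\kappa^2$, so they also hold for every $A\le\sigma^2$.

## 4. Edges are not too short

**Lemma 3.** *Let $a$ lie in a plain component $C$ of $S$, and let $u$ be its flip.*

(a) *We have $Q(a)\ge0.2359$. If $|C|=3$, then $Q(a)\ge0.364$.*

(b) *Suppose that $C$ has type $A$, $D$, $E$ or $B_2$, or that $C=B_n$ and $a\le n-3$. Then $Q(a)\ge\gamma$, with two exceptions. In both, the only edge from $u$ to $S$ has label 5 and ends at a leaf of $C$.*

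- (i) *The node $a$ is adjacent to that leaf, $Q(a)>0.473$ and $N'=17/18$.*
- (ii) *The node $a$ is joined to that leaf through a node of degree two, $Q(a)>0.571$ and $N'=9/10$.*

*Proof.* If $C'$ is heavy, compare the strengths in §2 with the values of $N$ in Lemma 1. Only two configurations give $Q(a)<\gamma$. In one, $a$ is attached to $C'=I_2(5)$ by a single simple edge at the node other than $u$. In the other, $u$ is node 1 of $C'=H_3$, and $a$ is attached by a single simple edge at node 3. These are (i) and (ii).

If $c(a,u)\ge\sqrt\gamma$, then $Q(a)\ge\kappa^2\ge\gamma$.

In all other cases, (L) shows that a Lannér subdiagram $L\subset S+u$ is a cycle through $a$ and $u$, with $L-u\subset C$. Computing $\kappa$ within $L$ gives the lower bounds $\frac12+\frac{\sqrt2}4>\sqrt\gamma$ for a triangle, $\frac14+\frac{\sqrt2}4$ for a square, and $\frac14+\frac{\sqrt2}6$ for the pentagon. This proves (a), and it proves (b) for triangles.

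For (b), let $L$ be a square or the pentagon. If $L-u$ contains a label 4, then $C=B_n$, $a=n-3$ and $\kappa\ge\frac12+\frac{\sqrt2}4$. Otherwise $L$ has a unique label 4, on an edge at $u$. If that edge is $au$, then $\kappa\ge\frac{\sqrt2}2+\frac18>\sqrt\gamma$. If not, the edge lies in $C'$, so $C'$ is $F_4$ or $B_r$.

For $F_4$ we have $\sigma'^2\ge12\cdot0.2359$ and $N'=1.116$, which suffices.

For $B_r$, the node $u$ has index $i\in\{r-1,r\}$, and $a$ is joined to $r$ and to some $j\in\{r-2,r-3\}$. Hence $\sigma'^2\ge(i+\sqrt2j)^2/(4i)$, and we obtain:

| | $i=2$ | $i=3$ | $i=r=4$ | $i=4,\ r=5$ | $i\ge5$ |
|---|---|---|---|---|---|
| $\sigma'^2\ge$ | 1.45 | 1.623 | 1.83 | 2.91 | $i-2$ |
| $\gamma(3N'-2)\le$ | 1.13 | 1.613 | 1.22 | 2.07 | $0.703i-0.74$ |

So $Q(a)\ge\gamma$. ∎

In case (ii) we still have $t\ge\gamma w(3N'-2)$, so Lemma 2(c) applies with $A=\gamma w$. In case (i), Lemma 2(b) with $\mu=0$ gives
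$$\alpha\ge\sqrt{1-17/(18N)}.\tag{4}$$

## 5. Plain components

A tip of a component of $S$ is *rich* if its quality is at least 2. It is *backed* if its neighbour has quality at least $1.64$.

**Proposition 4.** *Let $C$ be a plain component of $S$.*

(a) *If $C\ne A_1,A_2$, then $\mathcal E(C)\ge|C|/15$.*

(b) *Select one or more tips of $C$, each as rich or as backed. If $C$ has type $B$ or $D$, select only one. If $C=A_2$, select two only as rich tips. Then $\mathcal E(C)-|C|/15$ is at least the sum of the following credits: $1/12$ for each rich tip ($1/10$ if $C=A_2$), and $1/15$ for each backed tip.*

*Proof.* We use an elementary principle. Take a concave nondecreasing polygonal function starting at $(0,0)$, with slope $\tau_i$ on $[i-1,i]$. Suppose that $\beta_0=0$ and that $\beta_i$ lies on or above each vertex of the polygon. Then $\sum(\beta_i-\beta_{i-1})^2\ge\sum\tau_i^2$. This follows from $\Delta^2\ge2\tau\Delta-\tau^2$ and summation by parts.

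**Type $A_n$.** Put $\beta_i=\sqrt{w_i}\,\alpha_i$ and $\beta_0=\beta_{n+1}=0$. Then
$$\mathcal E(C)=\tfrac12\sum_{i=1}^{n+1}(\beta_i-\beta_{i-1})^2 .$$
For $n\ge3$, we bound the contribution $h$ of the first $\lfloor(n+1)/2\rfloor$ terms. The same bounds apply at the other end. Lemmas 2(c) and 3 give
$$\beta_i\ge\sqrt{w_i\Bigl(1-\frac1{1+2\gamma w_i}-\frac{f_n}{2f_{i-1}f_{n-i}}\Bigr)} .\tag{5}$$
In case (i) of Lemma 3 we have $i=2$ and use (4) instead. For each $n$ in the table below, (4) is stronger than (5).

If tip 1 is rich, Lemma 2(d) gives $\beta_1\ge r_1:=\sqrt{w_1}F(2w_1,1/N)$. If it is backed, then $\beta_2\ge r_2:=\sqrt{w_2}F(1.64w_2,1/N)$. In each formula $N$ is taken at the node concerned.

We obtain three lower bounds for $h$:

- $h_0$ uses the polygon through the listed bounds for $\beta_2,\beta_3,\dots$;
- $h_1$, for a rich tip, uses $r_1$ and the listed bounds from $\beta_3$ onwards;
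- $h_2$, for a backed tip, uses $r_2$ and, when $n\ge9$, the bound for $\beta_5$.

All entries are rounded down.

| $n$ | bounds for $\beta_2,\beta_3,\dots$ | $r_1$ | $r_2$ | $h_0$ | $h_1$ | $h_2$ |
|---|---|---|---|---|---|---|
| 3 | .639 | .694 | .869 | .102 | .240 | .188 |
| 4 | .752 | .713 | .993 | .141 | .254 | .246 |
| 5 | .810, .926 | .750 | 1.065 | .170 | .288 | .283 |
| 6 | .901, 1.030 | .776 | 1.140 | .211 | .317 | .324 |
| 7 | .967, 1.156 | .795 | 1.194 | .251 | .348 | .356 |
| 8 | 1.015, 1.247, 1.326 | .810 | 1.234 | .287 | .378 | .380 |
| 9 | 1.053, 1.317, 1.440, 1.500 | .822 | 1.267 | .321 | .408 | .410 |
| 10 | 1.084, 1.372, 1.529, 1.631 | .831 | 1.293 | .352 | .435 | .437 |
| 11 | 1.109, 1.417, 1.601, 1.735 | .839 | 1.314 | .380 | .461 | .461 |
| 12 | 1.130, 1.454, 1.659, 1.819, 1.895 | .846 | 1.332 | .408 | .486 | .483 |
| 13 | 1.168, 1.506, 1.729, 1.908, 2.009 | .864 | 1.359 | .444 | .522 | .511 |
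| 14 | 1.201, 1.550, 1.787, 1.982, 2.104 | .868 | 1.382 | .476 | .547 | .537 |
| 15 | 1.211, 1.588, 1.837, 2.045, 2.184, 2.263 | | | .503 | | |

In every row $h_0\ge n/30$. For $n\le13$ we also have $h_1\ge n/30+1/12$ and $h_2\ge n/30+1/15$. For $n=14$, a rich or backed tip would contradict (3).

The case $n=15$ contradicts (3). So does every $n>15$, because for fixed $i\le7$ both $w_i$ and $N$ increase with $n\ge15$.

For $A_1$, a rich tip has $\alpha^2\ge F(2,1)^2>0.17$. For $A_2$ we have
$$\mathcal E(C)\ge\tfrac23(\alpha_1^2+\alpha_2^2).\tag{6}$$
A rich tip of $A_2$ has $\alpha^2>0.28$, and the neighbour of a backed tip has $\alpha^2>0.23$. This proves (b) for $A_1$ and $A_2$.

**Types $B_n$ and $D_n$.** In standard orthonormal coordinates, $s_i:=\sqrt i\,\alpha_i=x_1+\dots+x_i$. This holds for $i\le n-1$ in $B_n$ and for $i\le n-2$ in $D_n$. Thus $\mathcal E(C)\ge\sum(s_i-s_{i-1})^2$. Since $z\in P$, the $s_i$ are nondecreasing.

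Let $i\le n-3$ in $B_n$, or $i\le n-5$ in $D_n$. Then $N=\frac43f_{i-1}$. Take $A=2\gamma i$, and use Lemma 2(c) for $i=2,3$ and Lemma 2(d) for $i\ge4$. At $i=2$, (4) is again stronger. Let $T_i$ be the sum of squared slopes up to $i$.

| $i$ | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|
| $s_i\ge$ | .9639 | 1.3128 | 1.6042 | 1.8787 | 2.1210 | 2.3401 |
| $T_i$ | .4645 | .5862 | .6711 | .7465 | .8052 | .8532 |

| $i$ | 8 | 9 | 10 | 11 | 12 |
|---|---|---|---|---|---|
| $s_i\ge$ | 2.5413 | 2.7284 | 2.9040 | 3.0698 | 3.2273 |
| $T_i$ | .8937 | .9287 | .9595 | .9870 | 1.0118 |

This excludes $B_n$ for $n\ge15$ and $D_n$ for $n\ge17$. It also gives $\mathcal E(B_n)\ge T_{n-3}$ for $5\le n\le14$. For $B_2,B_3,B_4$, Lemmas 2(c) and 3 at node $n-1$ give $\mathcal E\ge0.18,\ 0.206,\ 0.29$.

In $D_n$ we also use the branch node. Outside case (i) of Lemma 3, apply Lemma 2(d) with $A=2\gamma(n-2)$. For $n=5$, use $A=6\cdot0.571$ to allow for case (ii). This gives the following bounds. For $n\ge7$, the bound on $\mathcal E$ is $T_{n-5}+(s_{n-2}-s_{n-5})^2/3$, evaluated at the tabulated values.

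| $n$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| $s_{n-2}\ge$ | .78 | 1.022 | 1.380 | 1.680 | 1.940 | 2.173 | 2.385 |
| $\mathcal E\ge$ | .304 | .348 | .476 | .635 | .717 | .778 | .831 |

| $n$ | 11 | 12 | 13 | 14 | 15 | 16 |
|---|---|---|---|---|---|---|
| $s_{n-2}\ge$ | 2.581 | 2.764 | 2.936 | 3.100 | 3.2555 | 3.396 |
| $\mathcal E\ge$ | .875 | .913 | .945 | .974 | 1.0006 | 1.022 |

These bounds also hold in case (i). There we may assume that $u$ is attached to node $n$. Then node $n-3$ also has flip $u$, with $C'=H_4$, $\sigma'>2.995$ and $N'=27/32$. Lemma 2(a) gives
$$s_{n-2}\ge s_{n-3}\ge\sqrt{n-3}-\sqrt{N'/N}\big/\bigl(2.995\sqrt2\bigr).$$
The subtracted term is below $0.218$, and below $0.12$ for $n\ge14$. So the tabulated values remain valid.

This proves (a) for types $B$ and $D$. The same bounds already give (b) for $B_5,\dots,B_{13}$ and $D_7,\dots,D_{12}$.

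In $B_{14},D_{13},D_{14}$, a rich tip gives $s_1\ge0.654$, and a backed tip gives $s_2\ge1.086$. Join this new vertex to the old polygon at $i=3$, respectively $i=5$. The bound on $\mathcal E$ increases by more than $0.05$. This proves (b) for $D_{13}$ and contradicts (3) in rank 14.

It remains to prove (b) for $B_2,B_3,B_4,D_4,D_5,D_6$. A rich tip gives $s_1\ge0.574$, and $s_1\ge0.654$ in $B_4$. Using also the branch node in type $D$, we obtain $\mathcal E\ge0.32,\ 0.32,\ 0.42,\ 0.37,\ 0.42,\ 0.54$ respectively. A backed tip gives $\alpha_2^2>0.36$ in $B_2$ and $\alpha_2^2>0.43$ in the others. Together with $\mathcal E(D_6)\ge0.476$, these bounds suffice.

**Types $E_n$ and $F_4$.** Lemma 2(d) at the branch node, with $A=0.473w$, gives $\mathcal E>0.409,\ 0.50,\ 0.64$ for $E_6,E_7,E_8$. At a middle node of $F_4$, with $A=2.83$, it gives $\mathcal E>0.29$. ∎

## 6. Deficient components

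Call a component $X$ of $S$ *deficient* if $\mathcal E(X)<|X|/15$. By Proposition 4, it is $A_1$, $A_2$ or heavy.

For a flip $u$ of a node of $X$, write $1-\varepsilon$ for its load on $X$ and $\lambda$ for its load on $S-X$. Thus $\eta(u)=\lambda-\varepsilon$.

Suppose that $\lambda\le1/2$ and that the component of $u$ in $S-X+u$ is plain. Then $w_u\le2$ in that component. So the edges from $u$ to $S-X$ follow one of these patterns:

- **O0:** no edges;
- **O1:** one simple edge to a tip $y$ of a component $Y$;
- **O2:** one edge with label 4 to an isolated node $y$;
- **O3:** simple edges to two isolated nodes;
- **O4:** one simple edge to the middle of an $A_3$.

We need one further pattern, which has $\lambda>1/2$:

- **O5:** simple edges to an isolated node and to a tip $y$ of $A_n$ $(n\ge2)$, $B_n$ $(n\ge3)$ or $D_n$ $(n\ge5)$.

For a node of $A_1$ or $A_2$, consider the condition
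$$N'\le\tfrac13+\tfrac t2.\tag{$*$}$$
By Lemma 2(b), it implies $\alpha^2\ge1/15$ in $A_1$, and $\alpha^2\ge1/10$ in $A_2$. By (6), a deficient $A_1$ or $A_2$ therefore has a node violating $(*)$. Call the flips of all such nodes *critical*. For each deficient heavy component, the next proof chooses one critical flip.

**Proposition 5.** *Every deficient component $X$ has a critical flip. Each critical flip $u$ is joined to its component $X$ by a single edge and appears in this table.*

| $X$ | edge from $u$ to $X$ | $\varepsilon$ | pattern |
|---|---|---|---|
| $A_1$ | label $m\ge5$, or dashed | $\sin^2(\pi/m)$, or negative | O0–O3; O5 if $m=5$ |
| $A_2$ | label $m\ge5$, or dashed | $0.1273$ if $m=5$, otherwise negative | O0–O3 |
| $I_2(5)$ | simple | $0.2764$ | O1, O2, O3 |
| $I_2(5)$ | label 4 | $-0.4472$ | O0 |
| $I_2(7)$ | simple | $-0.3280$ | O0; O1 with $Y=A_1$ |
| $H_3$ | simple, at node 3 | $0.0955$ | O1, O2 |

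*If $X$ is $A_1$ or $A_2$, then in addition:*

1. *no node of $X$ has heavy $C'$;*
2. *$\eta(u)<1/2$, unless the pattern is O5;*
3. *in pattern O1 we have $Y\ne B_2,D_4$, and $Y=A_2$ implies $\eta(u)<0.43$.*

*Proof.* **The cases $A_1$ and $A_2$.** First suppose that a node $a$ of $X$ has heavy $C'$. We use $t=\sigma'^2w>1$ and the strengths in §2.

For $A_1$, either $\sigma'>1.152$ and $N'\le1.005$, or $\sigma'>1.34$ and $N'\le39/34$. Lemma 2(a) gives $\alpha^2>1/15$.

For $A_2$, the absence of parabolic subdiagrams leaves four possibilities:

- $\sigma'>1.038$ and $N'\le1.005$;
- $\sigma'>1.113$ and $N'=18/17$;
- $C'=H_4$;
- $u$ is node 3 of $C'=H_3$, and $a$ is attached to $C'$ only by a simple edge to $u$.

In the first three, Lemma 2(a) gives $\alpha^2>2/15$. In the fourth, the other node of $X$ also has flip $u$, with $C'=H_4$, so the third possibility applies to it. This proves assertion 1.

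So $C'$ is plain. Let $a$ violate $(*)$. By (L), either $c(a,u)\ge\sqrt\gamma$ or $X+u$ is a Lannér triangle. In both cases $\kappa^2\ge\gamma$.

The exception in Lemma 1(b) cannot occur for $u$ in $C'$. If it did, $A_p$ and $A_q$ would be components of $S$, contradicting (3) and Proposition 4. If $w'>2$, Lemma 1(b) therefore forces pattern O5 and $\kappa^2w<0.8$. This means $X=A_1$ and $m=5$, since $m=6$ would give a parabolic subdiagram.

If $w'\le2$, then
$$N'\le(w'+2)/3\le\tfrac56+\tfrac{w'}4.\tag{7}$$
Since $t=1+\eta(u)w'$, the failure of $(*)$ gives $\eta(u)<1/2$. If $u$ were joined to both nodes of $A_2$, this would force the labels to be 3 and 4, and $\lambda=0$. Then $(t,N')$ would be $(1.62\ldots,\frac{10}9)$ or $(1.94\ldots,1.24)$, and $(*)$ would hold.

In pattern O4, and in O1 with $Y=B_2$ or $D_4$, we have $w'=2$ and $N'\le1$. For $A_2$ this gives $(*)$, and for $A_1$ it gives $\alpha^2\ge F(2\gamma,1)^2>1/15$. So these patterns do not occur. Finally, in O1 with $Y=A_2$ we have $w'=3/2$ and $N'=52/45$, so the failure of $(*)$ gives $\eta(u)<0.43$.

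**The case $H_4$.** Lemma 2(d) at node 4 gives $\alpha^2\ge F(2.618,12/13)^2>0.2669>4/15$. So $H_4$ is not deficient.

In the remaining cases we use a consequence of (L). Suppose that $u$ is joined to $X$ by one edge with label 3 or 4, at node 3 if $X=H_3$. Suppose also that its component in $S-X+u$ is plain. Then its component in $S+u$ is a tree, so every Lannér subdiagram contains $X$. Hence *every node of $X$ has flip $u$*.

**The case $H_3$.** Choose $u$ to be the flip of node 3.

If $C'$ is heavy, then $t\ge2.618$ and $N'/N\le13/12$, so $\alpha^2>0.205$. Thus $C'$ is plain, and $u$ is joined to $X$ only at node 3. If $c(u,3)\ge\sqrt\gamma$, then $\sigma>1.538$, and Lemma 2(d) gives $\alpha^2>0.23$. So the label is 3 or 4, and node 1 also has flip $u$.

Consider the edge of $P$ belonging to node 1. For label 4, its component $C'$ is $B_3$ or $F_4$. For label 3, it has type $E$ if $\lambda>1/2$, it is $D_5$ in pattern O3, and it is $D_6$ in pattern O4. In all these cases $t\ge3.427$ and $N'/N\le1.33$, so $\alpha_1^2>0.2007$. Pattern O0 with label 3 contradicts $\eta>0$. Only the listed cases remain.

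**The case $I_2(m)$.** Write $X=\{a,b\}$. Choose $a$ so that it is adjacent to its flip $u$. This is possible: if a node is not adjacent to its flip, every Lannér subdiagram passes through the other node, which then has the same flip.

*Let $m=5$.* If $\sigma\ge\cot(\pi/5)$, Lemma 2(d) gives $\alpha^2>0.134$. So $u$ is joined to $X$ only at $a$, with label 3 or 4. If $C'$ is heavy, then either $t>2.09$ and $N'/N=1$, or $t\ge2.618$ and $N'/N<1.22$. Both give $\alpha^2>0.16$. So $C'$ is plain, and $b$ has flip $u$.

Now consider the edge of $P$ belonging to $b$.

- For label 4 and $\lambda>0$, the node $u$ is node $r-1$ of $B_r$ with $r\ge3$. Lemma 1(b) gives $N'/N\le0.366t+0.353$, so $\alpha_b^2>0.137$.
- For label 3 and $\lambda>1/2$, the node $u$ is the branch node of $D_r$ $(r\ge5)$, or the neighbour of a leaf in $E_r$ or $F_4$. Here $N'\le0.144w'+0.288$. Thus $N'/N\le0.322t+0.305$, and $\alpha_b^2>0.18$.
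- For label 3 and pattern O4, we have $t>1.894$ and $N'/N<1.056$, so $\alpha_b^2>0.135$.

Only the listed cases remain.

*Let $m\ge6$.* If $\sigma\ge1/(2\sin\frac\pi8)$, Lemma 2(d) gives $\alpha^2>0.135$. So $u$ is joined to $X$ by one simple edge and $m=7$, since $m=6$ would be parabolic. If $w'\ge2$, the second part of Lemma 2(d) gives $\alpha^2>0.137$.

Otherwise $u$ is an end of $C'=A_r$, and $b$ also has flip $u$. If $r\ge3$, Lemma 1(b) applied to the edge belonging to $b$ gives $N'/N\le0.372t+\frac13$, so $\alpha_b^2>0.139$. The cases $r=1,2$ are the listed ones. ∎

## 7. Critical flips almost exclude one another

Let $u$ be a critical flip with component $X$. Some tips outside $X$ also have flip $u$, and these supply credit.

- In pattern O1 or O2 with $\varepsilon>0$, the tip $y$ has flip $u$, with $C'=X+u$ and $\sigma'^2=c(u,y)^2/\varepsilon$. It is rich if $X=H_3$. It is also rich if $X\in\{A_1,A_2\}$ and $\varepsilon<c(u,y)^2/2$, because the table then gives $\sigma'^2>2.13$ and $N'\le1.005$.
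- For $X=A_1$ with $m=5$, in pattern O3 or O5, deleting $y$ leaves $u$ as node 2 of an $H_3$. So $y$ has flip $u$ and is rich. In O3, either node may serve as $y$.
- For $X=I_2(5)$ in pattern O3, deleting either isolated node leaves $u$ as node 3 of an $H_4$. Both nodes have flip $u$ and are rich.
- For $X=I_2(5)$ in pattern O1, we have $Y\ne A_1$ since $\eta>0$. Deleting the neighbour of $y$ leaves an $H_4$. That neighbour has flip $u$ and quality at least $1.538^2\cdot\frac{34}{49}>1.64$. So $y$ is backed.

Call $u$ *settled* in each of the following cases:

- $X\in\{A_1,A_2\}$ and the list above provides a rich tip;
- $X=I_2(5)$ in pattern O3;
- $X=H_3$ in pattern O2.

Call $u$ *special* if $X$ is $I_2(7)$ or $H_3$ and the pattern is O1 with $Y=A_1$. Call $u$ *mild* if $X\in\{A_1,A_2\}$ and $\eta(u)\ge0.381$.

**Lemma 6.** *Of any two distinct unsettled critical flips, one is special and the other is mild.*

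*Proof.* Let the flips be $u$ and $u'$. In this proof, primes refer to $u'$. Both have $\lambda\le1/2$. Both have $\eta<1/2$, except that a special flip with $X=I_2(7)$ has $\eta=0.57798\ldots$ So both sides of (1) are less than $0.58$.

Two nodes attached to a common heavy component have $\langle\bar u,\bar u'\rangle>2.34/4>0.58$. So $u$ and $u'$ share no heavy component.

**Step 1: $u$ is special with $X=I_2(7)$.** If $u'$ is not joined to $y$, then (1) forces $c(u,u')=1/2$ and $\eta'=1/(4\eta)=0.4325\ldots$ No row of the table with heavy $X$ gives this value, so $u'$ is mild.

If $c=c(u',y)>0$, then (1) forces $c(u,u')=0$ and $\eta'=c^2/(4\eta)$. If $X'=\{y\}$, then $\eta'\le c^2-\frac12$, which gives $\eta'>0.381$. Otherwise $\varepsilon'$ would be $0.1418\ldots$, $0.2837\ldots$ or $0.3918\ldots$, for patterns O1, O2, O3 respectively. None of these values occurs in the table.

We may now assume $\eta,\eta'<1/2$. Then (1) gives
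$$c(u,u')=0,\qquad 0<\langle\bar u,\bar u'\rangle=\sqrt{\eta\eta'}<\tfrac12.\tag{8}$$

**Step 2: $u'$ is not joined to $X$, and $u$ is not joined to $X'$.** Suppose that $u'$ is joined to $X$. Put $L=1-\varepsilon$, so that $\eta\le L-\frac12$.

If $X=A_1$, then $\eta\eta'\ge L/4$. By (8), $L<1$. But $L/4<\frac12(L-\frac12)$ gives $L>1$, a contradiction.

If $X=X'=A_2$, put $G=\sqrt{LL'}$. Then $G/2\le\sqrt{\eta\eta'}\le G-\frac12$. So $G\ge1$, contradicting (8).

It remains to treat $X=A_2=\{a,b\}\ne X'$, with $u$ joined to $a$. Put $c=c(u,a)$. The flip $u'$ has pattern O1. It is joined to $b$, since an edge to $a$ would contribute $2c/3>1/2$ to (8). The edge to $b$ contributes $c/3>1/4$. If $u$ were also joined to $X'$, the same reasoning would give a second contribution exceeding $1/4$, which is impossible.

Hence $\eta\eta'=c^2/9$, so $\eta\le c^2/3$ or $\eta'\le1/3$. Accordingly $u$ or $u'$ has load at most 1 on $S-b$, and is therefore the flip of $b$. Its component $C'$ is heavy, contradicting assertion 1 of Proposition 5.

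**Step 3: the shared component.** By (8) and Step 2, the flips share exactly one component $Y$, different from $X$ and $X'$. Sharing two isolated nodes would give $\langle\bar u,\bar u'\rangle=1/2$.

*Suppose they are attached at different nodes of $Y$.* If $Y$ is $B_2$ or $D_4$, then $\eta\eta'$ equals $1/8$ or $1/16$. But Proposition 5 gives $\eta,\eta'\in\{0.2236\ldots,0.4045\ldots\}$, so this is impossible.

Thus they are attached at opposite ends of $Y=A_n$, with $n\ge2$. Put $e=\frac12-\varepsilon$ and $\tau=\frac1{2(n+1)}$. Then $\eta=e-\tau$ and $\langle\bar u,\bar u'\rangle=\tau$. So (8) becomes
$$1/e+1/e'=2(n+1).$$
The possible values of $1/e$ are $6.472\ldots$, $4.472\ldots$, $3.207\ldots$, $2.828\ldots$, and positive numbers below $2.69$. Label 6 is excluded here, as it gives a parabolic subdiagram.

Up to order, the only solutions have $1/e'=1.527\ldots$, with $n=3$ or $n=2$. The first gives $\eta'>0.52$. The second gives $\eta'>0.48$ with $Y=A_2$. Both contradict Proposition 5.

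*Suppose they are attached at the same node $y$.* Then $\eta\eta'$ is the product of their loads on $Y$. Neither flip has $\eta$ equal to its load on $Y$, since its load on $S-y$ is not 1. So we may assume that $\eta$ is smaller than the load of $u$ on $Y$, and that $\eta'$ is larger than the load of $u'$ on $Y$. Since $\eta'<1/2$, the edge $u'y$ is simple and $Y$ has type $A$.

If $u$ had pattern O3, then $\varepsilon>1/4$ and $u$ would be settled. So its pattern is O1 or O2. With $c=c(u,y)$, equation (8) gives
$$0<\varepsilon=c^2w_y\Bigl(1-\frac{w_y}{4\eta'}\Bigr)<c^2w_y\Bigl(1-\frac{w_y}2\Bigr)\le\frac{c^2}2 .$$
Since $u$ is unsettled, this forces $X=H_3$, $c=1/2$ and $Y\in\{A_1,A_2\}$. For $Y=A_2$ we get $\eta'=0.467\ldots$, contradicting Proposition 5. For $Y=A_1$, the flip $u$ is special and $\eta'=0.4045\ldots$ The table then shows that $X'$ is $A_1$ or $A_2$, so $u'$ is mild. ∎

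## 8. Proof of the theorem

Give each critical flip the credit of the rich or backed tips found for it at the start of §7. When a tip from that list is an isolated node $y$, give the flip the whole surplus $\alpha_y^2-\frac1{15}$.

Proposition 4(b) covers these credits, for three reasons. Each tip has only one flip. When a backed tip of an $A_2$ is used, both nodes have the same flip. Finally, two critical flips cannot both be attached to a $B_2$ or a $D_4$, because they would be unsettled and not special, contrary to Lemma 6.

Define the *shortfall* of a critical flip to be $1-15\alpha^2$ if $X=A_1$, $1-10\alpha^2$ if $X=A_2$, and $|X|-15\mathcal E(X)$ if $X$ is heavy. In the first two cases, $\alpha$ belongs to the node violating $(*)$. Let $\delta(u)$ be the shortfall minus 15 times the credit. By Proposition 4 and (6),
$$15|x|^2\ge d-\sum_{u\text{ critical}}\delta(u).\tag{9}$$

**Settled flips have $\delta\le0$.** For $X=A_1$ or $A_2$, the credit is at least $1/12$. For $X=I_2(5)$ it is at least $1/6$. For $X=H_3$ it is at least $1/12$, and node 2 gives $\mathcal E(X)\ge F(2.618,1.24)^2>0.15$.

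**Special flips have $\delta<0.52$.** For $X=I_2(7)$, the node adjacent to $u$ gives $\mathcal E(X)\ge F(1.7706,1.1056)^2>0.101$. For $X=H_3$, node 3 and the node $y$ give
$$\mathcal E(X)+\alpha_y^2\ge F(1.206,85/81)^2+F(2.618,13/12)^2>0.2322 .$$

**Unsettled mild flips have $\delta<0.47$.** By (2) and (7), $N'\le0.6562t+0.1772$. Lemma 2(b) gives $\alpha^2>0.0354$ for $A_1$, and $\alpha^2>0.0531$ for $A_2$.

**Every critical flip has $\delta\le1$.** This is clear for $X=A_1$ or $A_2$. The heavy cases not yet covered are the following.

- In pattern O0, the node adjacent to $u$ has $\alpha\ge F(1.447,18/17)$ for $I_2(5)$, and $\alpha\ge F(1.327,1)$ for $I_2(7)$. Both give $\alpha^2>1/15$.
- For $I_2(5)$ in pattern O1, the credit is $1/15$.
- For $I_2(5)$ in pattern O2, the node of $X$ not adjacent to $u$ gives $\mathcal E(X)\ge F(1.894,1.313)^2>0.059$. Also $\alpha_y^2\ge F(1.809,18/17)^2>0.123$. The sum exceeds $2/15$.
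- For $H_3$ in pattern O1 with $Y=A_2$, the credit is $1/10$, and node 3 gives $\mathcal E(X)\ge F(1.356,1.092)^2>0.039$.
- For $H_3$ in pattern O1 with $Y\ne A_1,A_2$, the credit is $1/12$. At node 3 we have $t=(0.9045\ldots)w'\le1.8091$, and Lemma 1(c) gives $N'/N\le0.7229t$. Hence
$$\alpha\ge\bigl(1-\sqrt{0.7229}\bigr)\sqrt{t/(t-1)}>0.2238.$$
So $\mathcal E(X)>1/20$, and $\frac1{20}+\frac1{12}=\frac2{15}$.

No flip is both special and mild. By Lemma 6 there are therefore at most two unsettled critical flips. If there are two, their total $\delta$ is less than $0.52+0.47<1$. So $\sum\delta(u)\le1$ in every case.

Now (3) and (9) give
$$d-1\le15|x|^2<15 .$$
Hence $d\le15$. ∎
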